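\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ball}{\mathrm B}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Eta invariants, determinants and the density of states\\ of the Anderson model}
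\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the continuum Anderson model on $\RR^d$ with an arbitrary bounded, non-degenerate
single-site law, the Bernoulli law included. To a cube we attach a truncated eta invariant.
We bound its response to one coupling constant from below by the determinant of a path of
invertible operators, and we bound its fluctuations from above by rho invariants of
subdivisions. It follows that the integrated density of states is log-H\"older continuous,
with every exponent $\kappa<1/2$, at all energies and in every dimension $d\ge 2$. This solves
Simon's continuity problem for Anderson models. The earlier theorems, due to
Combes--Hislop--Klopp, Germinet--Klein and Bourgain--Klein, require respectively a law
without atoms, an energy in the region of localization, or $d\le 3$.
\end{abstract}

\tableofcontents

\section*{Introduction and main results}

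The integrated density of states of a Schr\"odinger operator $H=-\Delta+V$ on $\RR^d$ counts
the states per unit volume below a given energy. It is defined for several classes of
potentials, which we list in increasing order of generality:
\begin{itemize}
\item periodic potentials;
\item Anderson potentials $V_0(x)+\sum_{j\in\ZZ^d}\omega_j u(x-j)$, where $V_0$ is periodic,
$u\ge0$ is a compactly supported bump, and the $\omega_j$ are independent and identically
distributed;
\item general ergodic potentials.
\end{itemize}
A single geometric object covers all three. The group $\ZZ^d$ acts on a probability space
$(T,\nu)$ of configurations, and $H$ acts along the leaves of the foliated bundle
$\RR^d\times_{\ZZ^d}T$. The von Neumann algebra of this foliation has a trace $\tau^\nu$, and
the density of states is the measure $N(I)=\tau^\nu(\one_I(H))$. An atom of $N$ is an energy
which is an $L^2$-eigenvalue on a set of leaves of positive measure.

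Such atoms do not exist for periodic potentials, by a theorem of Thomas \cite{Th}. Craig and
Simon excluded them for ergodic operators on the line and on the lattice $\ZZ^d$
\cite{CS1,CS2}. To exclude them on $\RR^d$, $d\geq 2$, is Problem 14 in Simon's list
\cite{Si}. For the Anderson model the following results are available.
\begin{itemize}
\item Combes, Hislop and Klopp \cite{CHK}, completing a line of work started by Wegner
\cite{We}, proved that $N$ is as regular as the law of $\omega_0$. In particular $N$ has no
atom if this law has none.
\item Germinet and Klein \cite{GK}, building on Bourgain and Kenig \cite{BKe}, allowed an
arbitrary law. They proved log-H\"older continuity at the energies where the multiscale
analysis applies, for instance near the bottom of the spectrum.
\item Bourgain and Klein \cite{BKl} treated all bounded potentials and all energies, for
$d\le3$. They proved
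\begin{equation}\label{eq:logholder}
N([E-\ep,E+\ep])\le C\,\bigl(\log\tfrac1\ep\bigr)^{-\kappa}
\end{equation}
with $\kappa=1/4$ for $d=2$ and $\kappa=1/8$ for $d=3$.
\end{itemize}
The restriction $d\le3$ comes from the exponent $4/3$ in quantitative unique continuation.
Bourgain and Klein observe that, if $4/3$ could be replaced by any number larger than $1$,
their proof would give \eqref{eq:logholder} in all dimensions and for all $\kappa<1/2$.

None of these theorems applies to the Bernoulli model in dimension $d\ge4$ outside the region
of localization. Three questions therefore arise.
\begin{enumerate}
\item Is the integrated density of states of every Anderson model continuous, at all energies
and in all dimensions?
\item Does \eqref{eq:logholder} hold for these models with every $\kappa<1/2$?
\item Is there a corresponding estimate in finite volume, which does not use stationarity?
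\end{enumerate}

\noindent
{\it We show that the answer to each of these questions is yes. The unique continuation
principle is used only in its known form, with the exponent $4/3$.}

\medskip
The precise statements are Theorem \ref{th:main} and Corollary \ref{cor:ids}. To our
knowledge, continuity at all energies is new for laws with atoms in the dimensions $d\ge4$,
and the exponent is new in dimensions $2$ and $3$. The periodic background $V_0$ may be
replaced by any bounded stationary one. Thus an arbitrarily weak independent Bernoulli noise
makes the integrated density of states of any bounded ergodic potential continuous.

The method has a parallel in the work of Benameur and Piazza on foliated bundles \cite{BP}. There a
regularized spectral asymmetry, the eta invariant, is rewritten as the de la Harpe--Skandalis
determinant \cite{HS} of a path of invertible operators. One then studies a rho invariant,
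that is, a difference of eta invariants in which the local contributions cancel. We use analogues of
both steps, with two differences. Our path varies one coupling constant, and its determinant is
computed along a well chosen subspace. Our rho invariant compares a cube with the pieces of a
subdivision, rather than a leaf with its covering. No index theorem is needed.

Several ingredients are borrowed. The idea of playing unique continuation against a
square-root bound for monotone functions of independent variables is due to Bourgain and Kenig
\cite{BKe}, who use Sperner's lemma; see also \cite{DS}. We use instead the covariance form of
this bound, familiar from the analysis of Boolean functions \cite{OD}. Lemma
\ref{lem:variation} is the Birman--Solomyak formula \cite{BS}, and upper bounds for spectral
shifts with logarithmic losses go back to \cite{HKNSV}. The main new point is a \emph{lower}
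bound for the spectral shift caused by one site, proportional to the number of states near $E$
that live around this site. It requires neither localization nor a gap between eigenvalues.

\medskip
In Section \ref{sec:model} we describe the model, its foliated bundle and the trace.

In Section \ref{sec:eta} we define the truncated eta invariant and estimate its variation by
the determinant of a path.

In Section \ref{sec:rho} we bound the rho invariant of a subdivision and deduce a bound for
the variance of the eta invariant.

Section \ref{sec:main} contains the main theorem and an outline of the argument. The full
proof occupies Section \ref{sec:proof}.

\section{Random potentials and foliated bundles}\label{sec:model}

\subsection{The model}

Fix $d\ge2$ and real numbers $K\ge1$, $0<\delta\le1/24$ and $E_0>0$. We write $\Ball(y,r)$ for
the open Euclidean ball.

\begin{definition}\label{def:model}
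An \emph{Anderson operator} is a random operator
$$
H_\omega=-\Delta+V_\omega,\qquad V_\omega=V_0+\sum_{j\in\ZZ^d}\omega_j u_j,
$$
on $L^2(\RR^d)$, such that:
\begin{itemize}
\item $V_0$ is real and measurable, with $|V_0|\le K$;
\item each $u_j$ is measurable, and
$\delta\one_{\Ball(y_j,\delta)}\le u_j\le K\one_{\Ball(j,K)}$ for some point
$y_j\in j+[0,1)^d$;
\item the $\omega_j$ are independent real random variables, with $|\omega_j|\le K$ and
$\Var\omega_j\ge\delta$.
\end{itemize}
\end{definition}

\begin{example}\label{ex:iid}
Let $u\ge0$ be bounded, compactly supported, and bounded below by a positive constant on some
ball. Put $u_j=u(\cdot-j)$, and let the $\omega_j$ be independent with a common compactly
supported law $\mu$ which is not a point mass. After relabelling the sites, the conditions
above hold for suitable $K$ and $\delta$. The Bernoulli model is the case where $\mu$ is
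carried by two points.
\end{example}

All the potentials $V_\omega$ are bounded by $K_1:=K+K^2(2K+1)^d$. The letters $C,c$ denote
positive constants that depend only on $d,K,\delta,E_0$ and, in Section \ref{sec:proof}, on an
auxiliary exponent $\alpha$.

\subsection{The von Neumann algebra and its trace}\label{sub:trace}

Let $\ZZ^d$ act on a standard probability space $(T_0,\nu_0)$, preserving the measure. Let
$V_0(\theta_0,x)$ be real, measurable and bounded by $K$, with
$V_0(n\theta_0,x+n)=V_0(\theta_0,x)$ for $n\in\ZZ^d$. The periodic case is obtained when $T_0$
is a point. With $u$ and $\mu$ as in Example \ref{ex:iid}, set
$$
T=T_0\times[-K,K]^{\ZZ^d},\qquad \nu=\nu_0\otimes\mu^{\otimes\ZZ^d}.
$$
We obtain a $\ZZ^d$-equivariant family $H=(H_\theta)_{\theta\in T}$, which we call a
\emph{stationary Anderson model}. It is a leafwise operator on $\RR^d\times_{\ZZ^d}T$.

The essentially bounded measurable equivariant families $S=(S_\theta)$ of operators on
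$L^2(\RR^d)$ form a von Neumann algebra. If $\chi$ is the characteristic function of
$[0,1)^d$, then
$$
\tau^\nu(S)=\int_T\Tr(\chi S_\theta\chi)\,d\nu(\theta)
$$
is a faithful normal semifinite trace on it; see \cite[Section 2]{BP}. The \emph{density of
states} is the measure $N(I)=\tau^\nu(\one_I(H))$.

\subsection{Finite volumes}

A \emph{box} is a product of $d$ bounded open intervals with integer end points, and a
\emph{cube} is a box with equal sides. We write $H_\Lambda$ for the Dirichlet realization of
$H_\omega$ on a box $\Lambda$. The number of its eigenvalues in an interval $I$, counted with
multiplicity, is $N_\Lambda(I)$, and $N_\Lambda(\lambda):=N_\Lambda((-\infty,\lambda])$.

For a stationary model and $\phi\in C_c(\RR)$, the Pastur--Shubin formula states that
\begin{equation}\label{eq:PS}
\int\phi\,dN=\lim_{L\to\infty}L^{-d}\int_T\Tr\phi\bigl(H_{\theta,(0,L)^d}\bigr)\,d\nu(\theta);
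\end{equation}
see \cite{DIM} and \cite[Section 1]{BKl}.

\begin{lemma}\label{lem:weyl}
Let $\Lambda$ be a box, let $Y\subset\Lambda$ be measurable, and let $\lambda\le E_0+2$. Then
$\Tr\bigl(\one_Y\one_{(-\infty,\lambda]}(H_\Lambda)\one_Y\bigr)\le C|Y|$. In particular
$N_\Lambda(\lambda)\le C|\Lambda|$.
\end{lemma}

\begin{proof}
We have $\one_{(-\infty,\lambda]}(H_\Lambda)\le e^{\lambda}e^{-H_\Lambda}$. By the
Feynman--Kac formula, the kernel of $e^{-H_\Lambda}$ is at most $e^{K_1}(4\pi)^{-d/2}$.
\end{proof}

\section{Eta invariants and determinants of paths}\label{sec:eta}

\subsection{The truncated eta invariant}

Fix $E$ with $|E|\le E_0$, and $t\ge1$. From now on
$$
\ep=e^{-t},\qquad z=E+i\ep,\qquad I=[E-\ep,E+\ep],
$$
and
$$
g(\lambda)=\max\Bigl(\frac1{|\lambda-z|}-1,\,0\Bigr),\qquad
f(\lambda)=\int_\lambda^\infty g(\lambda')\,d\lambda'.
$$
The function $g$ is continuous and supported in $[E-1,E+1]$. It satisfies
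\begin{equation}\label{eq:g}
0\le g\le\frac1\ep,\qquad \int g\le2\operatorname{arsinh}(e^t)\le4t,\qquad
\frac1{|\lambda-z|}\le g(\lambda)+1 .
\end{equation}

\begin{definition}
The \emph{truncated eta invariant} of a box $\Lambda$ is
$$
\eta_\Lambda=\eta_\Lambda(\omega):=\Tr f(H_\Lambda)=\int g(\lambda)N_\Lambda(\lambda)\,d\lambda .
$$
\end{definition}

To explain the name, note that $f(E+x)=f(E)(1-\varphi(x))$, where $\varphi$ is odd and tends
to $\pm1$ at $\pm\infty$. So $\eta_\Lambda$ is an affine renormalization of the spectral
asymmetry of $H_\Lambda-E$. All scales between $\ep$ and $1$ enter it with about the same
weight. Since $u_j\ge0$ and $g\ge0$, it is a non-increasing function of each $\omega_j$.

\begin{lemma}\label{lem:variation}
Let $W\ge0$ be a bounded operator on $L^2(\Lambda)$, let $\sigma=\pm1$, and put
$H_s=H_\Lambda+\sigma sW$. Then
$$
|\Tr f(H_1)-\Tr f(H_0)|=\int_0^1\Tr\bigl(W^{1/2}g(H_s)W^{1/2}\bigr)\,ds .
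$$
\end{lemma}

\begin{proof}
By the theorem of Rellich and Kato \cite[Theorem VII.3.9]{Ka}, $H_s$ has an orthonormal basis
of eigenvectors $\psi_k(s)$, with eigenvalues $\lambda_k(s)$, which are analytic in $s$. We
have $\lambda_k'=\sigma\langle W\psi_k,\psi_k\rangle$. In particular $|\lambda_k'|\le\|W\|$,
so only finitely many branches meet the support of $f$ for $s\in[0,1]$. Hence
$$
\frac{d}{ds}\Tr f(H_s)=-\sigma\sum_k g(\lambda_k)\langle W\psi_k,\psi_k\rangle
=-\sigma\Tr\bigl(W^{1/2}g(H_s)W^{1/2}\bigr).
$$
The last trace is non-negative, and we integrate over $[0,1]$.
\end{proof}

\subsection{The determinant of a path along a subspace}

Let $M=(M_s)_{s\in[0,1]}$ be a $C^1$ path of invertible operators on a Hilbert space, with
$M_0=1$. The de la Harpe--Skandalis determinant of $M$ is, up to a constant factor, the
integral of $\Tr(\dot M_sM_s^{-1})$, when this trace makes sense. We need a variant.

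\begin{definition}
Let $\mathcal U$ be a subspace of finite dimension, and let $\Pi_s$ be the orthogonal
projection onto $M_s\mathcal U$. The \emph{determinant of $M$ along $\mathcal U$} is
$$
w_{\mathcal U}(M):=\int_0^1\re\Tr\bigl(\Pi_s\dot M_sM_s^{-1}\Pi_s\bigr)\,ds .
$$
\end{definition}

\begin{lemma}\label{lem:jacobi}
Let $a>0$. If $\|M_1v\|\ge a\|v\|$ for all $v\in\mathcal U$, then
$w_{\mathcal U}(M)\ge\dim\mathcal U\cdot\log a$.
\end{lemma}

\begin{proof}
Let $X_s$ be the restriction of $M_s$ to $\mathcal U$. Then $\dot X_s=\dot M_sM_s^{-1}X_s$ and
$\Pi_s=X_s(X_s^*X_s)^{-1}X_s^*$. By Jacobi's formula,
$$
\frac12\frac d{ds}\log\det(X_s^*X_s)=\re\Tr\bigl((X_s^*X_s)^{-1}X_s^*\dot X_s\bigr)
=\re\Tr\bigl(\Pi_s\dot M_sM_s^{-1}\Pi_s\bigr).
$$
Therefore $w_{\mathcal U}(M)=\frac12\log\det(X_1^*X_1)$, and $X_1^*X_1\ge a^2$.
\end{proof}

\begin{proposition}\label{prop:shift}
Let $W$, $\sigma$ and $H_s$ be as in Lemma \ref{lem:variation}, and let $P=\one_I(H_0)$.
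Suppose that $\beta>0$, and that $\langle W\psi,\psi\rangle\ge\beta\|\psi\|^2$ on an
$n$-dimensional subspace of $\Ran P$. Then
$$
|\Tr f(H_1)-\Tr f(H_0)|\ \ge\ n\Bigl(\log\frac{\beta}{2\ep}-\|W\|\Bigr).
$$
\end{proposition}

\begin{proof}
Set
$$
G_s=W^{1/2}(H_s-z)^{-1}W^{1/2},\qquad M_s=1+\sigma sG_0 .
$$
The resolvent identity gives $G_0=G_sM_s=M_sG_s$. So $M_s$ is invertible, with inverse
$1-\sigma sG_s$, and
\begin{equation}\label{eq:logder}
\dot M_sM_s^{-1}=\sigma G_s .
\end{equation}

By the min-max principle, the finite rank operator $PWP$ has at least $n$ eigenvalues
$\ge\beta$. It has the same non-zero eigenvalues as $W^{1/2}PW^{1/2}$. We may thus choose an
$n$-dimensional subspace $\mathcal U$ on which
$\langle W^{1/2}PW^{1/2}v,v\rangle\ge\beta\|v\|^2$. Now
$\im(H_0-z)^{-1}=\ep|H_0-z|^{-2}\ge P/(2\ep)$. Hence, for $v\in\mathcal U$,
$$
\|M_1v\|\,\|v\|\ge|\im\langle M_1v,v\rangle|=\langle(\im G_0)v,v\rangle
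\ge\frac\beta{2\ep}\|v\|^2 .
$$
Lemma \ref{lem:jacobi} yields $w_{\mathcal U}(M)\ge n\log(\beta/2\ep)$.

In the other direction, \eqref{eq:g} gives $\sigma\re(H_s-z)^{-1}\le g(H_s)+1$. Together with
\eqref{eq:logder} this shows that
$$
\re\Tr\bigl(\Pi_s\dot M_sM_s^{-1}\Pi_s\bigr)\le\Tr\bigl(W^{1/2}g(H_s)W^{1/2}\bigr)+n\|W\| .
$$
We integrate over $s$ and apply Lemma \ref{lem:variation}.
\end{proof}

\begin{remark}
The subspace $\mathcal U$ cannot be dispensed with. The real part of the full determinant is
formally $\Tr(\log|H_1-z|-\log|H_0-z|)$. It changes sign when $H_0$ and $H_1$ are exchanged,
so it has mean zero when these two operators have the same law. Along $\mathcal U$ only the
expanding directions are retained.
\end{remark}

\section{Rho invariants of subdivisions}\label{sec:rho}

\subsection{Cutting a cube}

The next statement is deterministic. What matters in it is that the error is linear both in
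the area of the cuts and in $\log(1/\gamma)$.

\begin{proposition}\label{prop:cut}
Let a cube $\Lambda$ of side $L$ be cut into boxes $\Lambda_i$ by $h$ hyperplanes, each of the
form $\{x_p=q\}$ with $q\in\ZZ$. For $|\lambda|\le E_0+1$ and $0<\gamma\le1/2$ we have
$$
\sum_iN_{\Lambda_i}(\lambda)\ \le\ N_\Lambda(\lambda)\ \le\
\sum_iN_{\Lambda_i}(\lambda+\gamma)+C\,hL^{d-1}\log\frac1\gamma .
$$
\end{proposition}

\begin{proof}
The first inequality is Dirichlet bracketing. For the second we may assume $h\ge1$. We shall
build a barrier of finite rank around the cuts, and show that the low eigenfunctions are small
on them.

\smallskip
\noindent\emph{The barrier.}
Put $A=K_1+E_0+1$. Let $k$ be the least positive integer such that
$b:=\pi^2k^2\ge K_1+4(A+6)$. Let $m$ be the least positive integer such that
$2(A+6)4^{1-m}\le\gamma$, so that $m\le C\log(1/\gamma)$. Denote by $D(x)$ the distance from
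$x$ to the union of the hyperplanes, and set $S_l=\{x\in\Lambda: D(x)<l\}$ for $1\le l\le m$.
Up to a null set, $S_l$ is a union of unit cubes, and $|S_m|\le2mhL^{d-1}$.

Divide each unit cube of $S_m$ into $k^d$ cells $Q$ of side $1/k$, and define
$$
\Xi\psi=b\sum_Q\Bigl(\frac1{|Q|}\int_Q\psi\Bigr)\one_Q,\qquad \widetilde H=H_\Lambda+\Xi .
$$
Let $\mathfrak q$ be the quadratic form of $\widetilde H$ on $H^1_0(\Lambda)$, and let
$\Pi=\one_{(-\infty,\lambda]}(\widetilde H)$. Since $\Xi\ge0$, the operators
$\widetilde H\Pi$ and $(\widetilde H-\lambda)\Pi$ have norm at most $A$. By the min-max
principle,
\begin{equation}\label{eq:rank}
N_\Lambda(\lambda)\le\rank\Pi+\rank\Xi\le\rank\Pi+C\,hL^{d-1}\log(1/\gamma).
\end{equation}
The first non-zero Neumann eigenvalue of a cell is $b$. Adding the Poincar\'e inequalities of
the cells, we obtain
\begin{equation}\label{eq:barrier}
\mathfrak q(\phi)\ge(b-K_1)\|\phi\|^2\ge4(A+6)\|\phi\|^2
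\quad\text{if $\phi\in H^1_0(\Lambda)$ vanishes outside $S_m$.}
\end{equation}

\smallskip
\noindent\emph{A localization formula.}
Let $\zeta:\Lambda\to[0,1]$ be a $1$-Lipschitz function of $D$ which is constant outside
$S_l$. For $\psi\in\Ran\Pi$ a direct computation gives
\begin{multline*}
\mathfrak q(\zeta\psi)-\re\langle\widetilde H\psi,\zeta^2\psi\rangle\\
=\int|\nabla\zeta|^2|\psi|^2-\frac b2\sum_Q\frac1{|Q|}\iint_{Q\times Q}
(\zeta(x)-\zeta(y))^2\psi(x)\overline{\psi(y)}\,dx\,dy .
\end{multline*}
The oscillation of $\zeta$ on a cell is at most $1/k$, and it is zero for cells outside $S_l$.
So the right-hand side is at most $(1+\pi^2/2)\|\one_{S_l}\psi\|^2$. With
$a_l:=\|\one_{S_l}\Pi\|$ we get
\begin{equation}\label{eq:ims}
\mathfrak q(\zeta\psi)\le\re\langle\widetilde H\psi,\zeta^2\psi\rangle+6a_l^2\|\psi\|^2 .
\end{equation}

\smallskip
\noindent\emph{Decay inside the barrier.}
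For $1\le l<m$, take $\zeta=\min(1,\max(l+1-D,0))$. This function is $1$ on $S_l$ and $0$
outside $S_{l+1}$. Both $\psi$ and $\widetilde H\psi$ lie in $\Ran\Pi$, so
$|\langle\widetilde H\psi,\zeta^2\psi\rangle|\le Aa_{l+1}^2\|\psi\|^2$. From
\eqref{eq:barrier} and \eqref{eq:ims} we deduce
$$
4(A+6)\|\one_{S_l}\psi\|^2\le\mathfrak q(\zeta\psi)\le(A+6)a_{l+1}^2\|\psi\|^2 .
$$
Thus $a_l\le a_{l+1}/2$. Since $a_m\le1$, it follows that $a_1^2\le4^{1-m}\le\gamma/(2(A+6))$.

\smallskip
\noindent\emph{Conclusion.}
Now take $\zeta=\min(1,D)$. For $\psi\in\Ran\Pi$ we have
$\zeta\psi\in\bigoplus_iH^1_0(\Lambda_i)$ and
$\|\zeta\psi\|^2\ge(1-a_1^2)\|\psi\|^2\ge\frac12\|\psi\|^2$. Moreover
$\langle(\widetilde H-\lambda)\psi,\psi\rangle\le0$, and $1-\zeta^2$ vanishes outside $S_1$.
Hence \eqref{eq:ims} gives
$$
\mathfrak q(\zeta\psi)-\lambda\|\zeta\psi\|^2
\le|\langle(\widetilde H-\lambda)\psi,(1-\zeta^2)\psi\rangle|+6a_1^2\|\psi\|^2
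\le(A+6)a_1^2\|\psi\|^2\le\gamma\|\zeta\psi\|^2 .
$$
The form of $\bigoplus_iH_{\Lambda_i}$ is at most $\mathfrak q$ on its domain. It is therefore
at most $\lambda+\gamma$ on the unit sphere of $\zeta\Ran\Pi$, a space of dimension
$\rank\Pi$. So $\rank\Pi\le\sum_iN_{\Lambda_i}(\lambda+\gamma)$, and we finish with
\eqref{eq:rank}.
\end{proof}

\subsection{The rho invariant and the fluctuations of eta}

\begin{definition}
Let $\Lambda$ be a cube whose side is a power of $2$. If the side is at least $2$, let
$\Lambda_1,\dots,\Lambda_{2^d}$ be the cubes obtained by halving all the edges. The \emph{rho
invariant} of $\Lambda$ is
$$
\rho_\Lambda:=\eta_\Lambda-\sum_i\eta_{\Lambda_i}.
$$
For a unit cube we set $\rho_\Lambda:=\eta_\Lambda$.
\end{definition}

For a cube of side $\ell$, the eta invariant may be of order $t\ell^d$. In the rho invariant
the volume term cancels.

\begin{proposition}\label{prop:rho}
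If the side $\ell$ of $\Lambda$ is a power of $2$ and $\ell\le t^2$, then
$0\le\rho_\Lambda\le Ct^2\ell^{d-1}$ for every $\omega$.
\end{proposition}

\begin{proof}
For $\ell=1$ this follows from Lemma \ref{lem:weyl} and \eqref{eq:g}. For $\ell\ge2$, put
$\bar N=\sum_iN_{\Lambda_i}$, and apply Proposition \ref{prop:cut} with $h=d$ and
$\gamma=\ep/\ell$. Since $\ell\le t^2\le e^t$, we have $\log(1/\gamma)\le2t$. We obtain
$$
0\le\rho_\Lambda\le\int g(\lambda)\bigl(\bar N(\lambda+\gamma)-\bar N(\lambda)\bigr)\,d\lambda
+Ct\ell^{d-1}\int g .
$$
The last term is at most $Ct^2\ell^{d-1}$. As $\bar N$ is non-negative and non-decreasing, the
first term is at most
$$
\frac1\ep\int_{E-1}^{E+1}\bigl(\bar N(\lambda+\gamma)-\bar N(\lambda)\bigr)\,d\lambda
\le\frac\gamma\ep\,\bar N(E+2)\le C\ell^{d-1}.\qedhere
$$
\end{proof}

We write $\sd$ for the standard deviation.

\begin{corollary}\label{cor:var}
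Under the same hypotheses, $\sd(\eta_\Lambda)\le Ct^2\ell^{d-1}\log(2\ell)$.
\end{corollary}

\begin{proof}
Write $\ell=2^p$, and let $\mathcal D_k$ be the subdivision of $\Lambda$ into cubes of side
$2^k$. By telescoping,
$$
\eta_\Lambda=\sum_{k=0}^pZ_k,\qquad Z_k=\sum_{\Lambda'\in\mathcal D_k}\rho_{\Lambda'} .
$$
The variable $\rho_{\Lambda'}$ depends only on the $\omega_j$ with $j$ within distance $K$ of
$\Lambda'$. So each term of $Z_k$ is correlated with at most $C$ terms of $Z_k$. By
Proposition \ref{prop:rho},
$$
\sd(Z_k)\le C(\ell/2^k)^{d/2}\,t^2\,2^{k(d-1)}\le Ct^2\ell^{d-1},
$$
where we used $d/2\le d-1$. The triangle inequality for $\sd$ completes the proof.
\end{proof}

\section{On the continuity of the density of states}\label{sec:main}

We can now formulate our main result. Its first form is a Wegner-type estimate, for which no
stationarity is required.

\begin{theorem}\label{th:main}
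Let $d\ge2$, $0<\kappa<1/2$ and $E_0>0$. There is a constant
$C_\kappa=C(d,K,\delta,E_0,\kappa)$ with the following property. For every Anderson operator
as in Definition \ref{def:model}, every $|E|\le E_0$, every $0<\ep\le1/2$ and every cube
$\Lambda$ of side $L\ge(\log\frac1\ep)^2$,
$$
\EE\,N_\Lambda([E-\ep,E+\ep])\le C_\kappa\,L^d\,\bigl(\log\tfrac1\ep\bigr)^{-\kappa}.
$$
\end{theorem}

\begin{corollary}\label{cor:ids}
For a stationary Anderson model in any dimension $d\ge2$, the density of states satisfies
\eqref{eq:logholder} for every $\kappa<1/2$ and $0<\ep\le1/2$, with a constant that is locally
uniform in $E\in\RR$. In particular the integrated density of states is continuous on $\RR$,
and any given energy is almost surely not an eigenvalue.
\end{corollary}

\noindent{\bf Outline of the proof.}
We work in a cube $\Lambda$ of side $\ell\approx r^2$, where $r$ is slightly smaller than
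$t^{3/4}$. Let $\varrho=\ell^{-d}\,\EE N_\Lambda(I)$. Logarithms of $t$ and boundary terms are
ignored in this outline. The steps are the following:
\begin{itemize}
\item on average, about $\varrho r^d$ states with energy in $I$ live within distance $r$ of a
given site; by unique continuation, their mass on the support of that site is much larger than
$\ep$;
\item by Proposition \ref{prop:shift}, resampling the site changes $\eta_\Lambda$ by at least
a multiple of $t\varrho r^d$, on average;
\item since $\eta_\Lambda$ is monotone, these changes add up, and
$|\Cov(\eta_\Lambda,\sum_j\omega_j)|\gtrsim t\varrho r^d\ell^d$;
\item by Corollary \ref{cor:var}, this covariance is $\lesssim t^2\ell^{d-1}\ell^{d/2}$; hence
$\varrho\lesssim t/\ell\approx t^{-1/2}$;
\item by Proposition \ref{prop:cut}, passing to larger cubes costs another $t/\ell$.
\end{itemize}
The dimension drops out in the fourth step, because $\ell^{d/2}\approx r^d$. The resulting
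bound is non-trivial because $4/3<2$.

\begin{remark}
Independence and the sign of the $u_j$ are both used in an essential way. We make no claim
about ergodic potentials without an Anderson component, and we do not claim that $1/2$ is the
best exponent. For regular laws \cite{CHK} gives a better modulus of continuity, and the same
is true of \cite{GK} in the region of localization.
\end{remark}

\section{Proof of the main theorem: details}\label{sec:proof}

Choose $\alpha\in(1/2,3/4)$ with $2\alpha-1>\kappa$. Put $r=t^\alpha$, and let $\ell$ be the
power of $2$ such that $r^2\le\ell<2r^2$. We assume that $t$ exceeds a constant depending only
on $d,K,\delta,E_0,\alpha$. In particular $\ell\le t^2$. In the first two subsections
$\Lambda$ is any cube of side $\ell$, and $P=\one_I(H_\Lambda)$.

\subsection{Consequences of unique continuation: the effect of one site}

We quote the quantitative unique continuation principle of Bourgain and Kenig \cite{BKe}, in
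the version for approximate solutions given in \cite[Theorem 3.4]{BKl}. Only the following
special case is needed.

\begin{theorem}[Bourgain--Kenig, Bourgain--Klein]\label{th:ucp}
Given $d$, $K_2>0$ and $0<\delta\le1/24$, there is a constant $C_1$ with the following
property. Let $\Omega\subset\RR^d$ be open, let $U$ be real and measurable with $|U|\le K_2$,
and let $\psi\in H^2(\Omega)$ be real. Let $r\ge2$ and $\Ball(y,20r)\subset\Omega$, and put
$\Theta=\{x:1\le|x-y|\le r\}$. If $\|\psi\|_{L^2(\Theta)}\ge e^{-r}\|\psi\|_{L^2(\Omega)}$,
then
$$
r^{-C_1r^{4/3}}\|\psi\|^2_{L^2(\Theta)}\le\|\psi\|^2_{L^2(\Ball(y,\delta))}
+\|(-\Delta+U)\psi\|^2_{L^2(\Omega)} .
$$
\end{theorem}

Let $\mathcal J$ be the set of sites $j$ such that $\Ball(y_j,20r)\subset\Lambda$. It has at
most $\ell^d$ elements. For $j\in\mathcal J$, put $\Theta_j=\{x:1\le|x-y_j|\le r\}$. Let
$n_j=n_j(\omega)$ be the number of eigenvalues of $P\one_{\Theta_j}P$ that are at least
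$\ell^{-d}$.

\begin{lemma}\label{lem:count}
For every $\omega$,
$$
N_\Lambda(I)\le Cr^{-d}\sum_{j\in\mathcal J}n_j+Cr\ell^{d-1}.
$$
\end{lemma}

\begin{proof}
We have $0\le P\one_{\Theta_j}P\le1$, and $\rank P\le C\ell^d$ by Lemma \ref{lem:weyl}. Hence
$\Tr(P\one_{\Theta_j}P)\le n_j+C$.

Let $Y$ be the set of points of $\Lambda$ within distance $21r$ of $\partial\Lambda$, so that
$|Y|\le Cr\ell^{d-1}$. If $x\in\Lambda\setminus Y$, every $j$ with $|y_j-x|\le r$ belongs to
$\mathcal J$. Each unit cell contains one point $y_j$, so
$\sum_{j\in\mathcal J}\one_{\Theta_j}\ge cr^d$ on $\Lambda\setminus Y$. Using Lemma
\ref{lem:weyl} on $Y$, we find
$$
\Tr P\le C|Y|+Cr^{-d}\sum_{j\in\mathcal J}\Tr(P\one_{\Theta_j}P)
\le Cr\ell^{d-1}+Cr^{-d}\sum_{j\in\mathcal J}n_j+Cr^{-d}\ell^d .
$$
The last term is absorbed by the first, since $\ell<2r^2\le2r^{d+1}$.
\end{proof}

\begin{proposition}\label{prop:site}
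Let $j\in\mathcal J$. Suppose that $\omega,\omega'\in[-K,K]^{\ZZ^d}$ differ only at $j$, and
that $|\omega_j-\omega_j'|\ge\delta$. Then
$$
|\eta_\Lambda(\omega')-\eta_\Lambda(\omega)|\ge\frac t4\,n_j(\omega).
$$
\end{proposition}

\begin{proof}
Let $\mathcal V\subset\Ran P$ be spanned by the eigenvectors of $P\one_{\Theta_j}P$ with
eigenvalue at least $\ell^{-d}$. It has dimension $n_j(\omega)$ and is stable under complex
conjugation. As $\Lambda$ is convex, $\mathcal V\subset H^2(\Lambda)$. A real
$\psi\in\mathcal V$ satisfies
$$
\|\psi\|^2_{L^2(\Theta_j)}\ge\ell^{-d}\|\psi\|^2\ge e^{-2r}\|\psi\|^2,\qquad
\|(H_\Lambda-E)\psi\|\le\ep\|\psi\| .
$$
We apply Theorem \ref{th:ucp} with $\Omega=\Lambda$, $U=V_\omega-E$ and $K_2=K_1+E_0$. Because
$4\alpha/3<1$, we have $r^{4/3}\log r=o(t)$. Therefore, for $t$ large,
$$
\|\psi\|^2_{L^2(\Ball(y_j,\delta))}\ge\bigl(r^{-C_1r^{4/3}}\ell^{-d}-\ep^2\bigr)\|\psi\|^2
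\ge2\delta^{-2}\ep^{1/2}\|\psi\|^2 .
$$
Separating real and imaginary parts, we see that this holds for all $\psi\in\mathcal V$.

Put $W=|\omega_j'-\omega_j|\,u_j$, and let $\sigma$ be the sign of $\omega_j'-\omega_j$. Then
$\|W\|\le2K^2$, and $\langle W\psi,\psi\rangle\ge2\ep^{1/2}\|\psi\|^2$ on $\mathcal V$.
Proposition \ref{prop:shift} with $\beta=2\ep^{1/2}$ gives
$$
|\eta_\Lambda(\omega')-\eta_\Lambda(\omega)|\ge n_j(\omega)\Bigl(\frac t2-2K^2\Bigr)
\ge\frac t4\,n_j(\omega).\qedhere
$$
\end{proof}

\subsection{Consequences of independence: the estimate at one scale}

\begin{proposition}\label{prop:scale}
For every cube $\Lambda$ of side $\ell$, we have
$\EE\,N_\Lambda(I)\le C\,\ell^{d-1}\,t\log t$.
\end{proposition}

\begin{proof}
Fix $j\in\mathcal J$, and let $\omega'$ be obtained from $\omega$ by replacing $\omega_j$ with
an independent copy $\omega_j'$. Then
$$
\Cov(\eta_\Lambda,\omega_j)=\tfrac12\,\EE\bigl[(\eta_\Lambda(\omega)-\eta_\Lambda(\omega'))
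(\omega_j-\omega_j')\bigr].
$$
Since $\eta_\Lambda$ is non-increasing in $\omega_j$, the product under the expectation is
never positive. Proposition \ref{prop:site} then gives
$$
-\Cov(\eta_\Lambda,\omega_j)\ge\frac t8\,\EE\Bigl[n_j(\omega)\,|\omega_j-\omega_j'|\,
\one_{\{|\omega_j-\omega_j'|\ge\delta\}}\Bigr].
$$
For each $x\in[-K,K]$ we have $\EE(\omega_j'-x)^2\ge\Var\omega_j\ge\delta$ and
$|\omega_j'-x|\le2K$. Consequently
$$
\EE\bigl[|\omega_j'-x|\,\one_{\{|\omega_j'-x|\ge\delta\}}\bigr]
\ge\frac{\delta-\delta^2}{2K}\ge\frac\delta{4K}.
$$
Conditioning on $\omega$, we obtain $-\Cov(\eta_\Lambda,\omega_j)\ge ct\,\EE n_j$.

We sum over $j\in\mathcal J$. By independence,
$\sd(\sum_{j\in\mathcal J}\omega_j)\le K\ell^{d/2}$. The Cauchy--Schwarz inequality and
Corollary \ref{cor:var} yield
$$
ct\sum_{j\in\mathcal J}\EE n_j\le-\Cov\Bigl(\eta_\Lambda,\sum_{j\in\mathcal J}\omega_j\Bigr)
\le Ct^2\ell^{d-1}\log(2\ell)\cdot\ell^{d/2}.
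$$
We insert this bound in Lemma \ref{lem:count}. Since $\ell^{d/2}\le2^{d/2}r^d$,
$\log(2\ell)\le C\log t$ and $r\le t$, we get
$$
\EE\,N_\Lambda(I)\le C\,\frac{\ell^{d/2}}{r^d}\,\ell^{d-1}\,t\log t+Cr\ell^{d-1}
\le C\,\ell^{d-1}\,t\log t .\qedhere
$$
\end{proof}

\subsection{Large cubes and the infinite volume limit}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\Lambda$ be a cube of side $L\ge t^2$. Starting from one corner, cut it in each
coordinate direction at the multiples of $\ell$. This uses $h\le dL/\ell$ hyperplanes. Among
the resulting boxes $\Lambda_i$, at most $(L/\ell)^d$ are cubes of side $\ell$, and the others
have total volume at most $d\ell L^{d-1}$.

Apply the upper bound of Proposition \ref{prop:cut} with $\lambda=E+\ep/2$ and $\gamma=\ep/2$,
and its lower bound with $\lambda=E-\ep$. We obtain
$$
N_\Lambda\bigl([E-\tfrac\ep2,E+\tfrac\ep2]\bigr)
\le N_\Lambda(E+\tfrac\ep2)-N_\Lambda(E-\ep)
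\le\sum_iN_{\Lambda_i}(I)+C\,L^d\,\frac t\ell .
$$
We use Proposition \ref{prop:scale} for the cubes of side $\ell$, and Lemma \ref{lem:weyl} for
the remaining boxes. This gives
$$
L^{-d}\,\EE\,N_\Lambda\bigl([E-\tfrac\ep2,E+\tfrac\ep2]\bigr)
\le C\Bigl(\frac{t\log t}\ell+\frac\ell L\Bigr)
\le C\bigl(t^{1-2\alpha}\log t+t^{2\alpha-2}\bigr)\le C_\kappa\,t^{-\kappa},
$$
because $2\alpha-1>\kappa$ and $2-2\alpha>1/2>\kappa$.

This is the assertion of the theorem for the half-width $\ep/2$, since $\log(2/\ep)$ lies
between $t$ and $2t$. It has been proved for all half-widths below a constant. For the
remaining ones it follows from Lemma \ref{lem:weyl}, after increasing $C_\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ids}]
For each fixed $\theta_0\in T_0$ the model is an Anderson operator, with the same constants
$K$ and $\delta$. So the estimate of Theorem \ref{th:main} may be integrated over $T_0$. Let
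$\ep\le1/4$, and choose a continuous $\phi$ with
$\one_{[E-\ep,E+\ep]}\le\phi\le\one_{[E-2\ep,E+2\ep]}$. By \eqref{eq:PS},
$$
N([E-\ep,E+\ep])\le\int\phi\,dN\le C_\kappa\bigl(\log\tfrac1{2\ep}\bigr)^{-\kappa}
\le2C_\kappa\bigl(\log\tfrac1\ep\bigr)^{-\kappa}.
$$
The range $1/4<\ep\le1/2$ is covered by the local finiteness of $N$. As $E_0$ is arbitrary,
$N(\{E\})=0$ for every $E\in\RR$. Finally $\tau^\nu$ is faithful, so
$\one_{\{E\}}(H_\theta)=0$ for $\nu$-almost every $\theta$.
\end{proof}

\end{document}
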